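\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\II}{\mathrm{I\!I}}

\begin{document}

\title[Positive energy for magnetic flux tubes]{Positive energy theorems for Melvin's universe and the magnetic AdS solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Melvin's magnetic universe uniquely minimizes the Brown-York energy among mean convex fill-ins of a flat torus with given magnetic flux. We also determine the infimum of the energy of asymptotically locally hyperbolic data with a Wilson line. For time-symmetric and maximal data, this confirms the ground states and the phase transition proposed by Anabal\'on and Ross. Both results hold in dimension $3 \leq n \leq 7$, require no symmetry, and include the case of equality.
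\end{abstract}

\section{Introduction}

In 1964, Melvin \cite{Melvin} described a static solution of the Einstein-Maxwell equations in which a tube of magnetic flux is held together by its own gravity. Thorne \cite{Thorne1} introduced an energy for cylindrically symmetric fields, and showed in \cite{Thorne2} that Melvin's universe withstands radial perturbations of any size. As far as we know, it has remained open whether this solution minimizes energy once the symmetry is dropped.

For a negative cosmological constant, the corresponding solutions are the magnetic AdS solitons \cite{Astorino}, \cite{Kastor-Traschen}. At infinity, their flux $\Phi$ appears as a Wilson line around a contractible circle. Kastor and Traschen \cite{Kastor-Traschen} found two branches of solitons and asked which of them is stable. Anabal\'on and Ross \cite{Anabalon-Ross} compared the energies of the known solutions. They proposed that the ground state is the soliton of lower energy as long as $\Phi$ is below a critical value $\Phi_*$, and that it is a hyperbolic cusp of energy zero for $\Phi>\Phi_*$. For $\Phi=0$, this is the conjecture of Horowitz and Myers \cite{Horowitz-Myers}, which Brendle and Hung \cite{BH1}, \cite{BH2} proved for Riemannian data in dimension at most $7$. For $\Phi=\Phi_*$ and three space dimensions, a bound was derived from the supersymmetry algebra in \cite{ACGGT}. We are not aware of a sharp bound for any other value of $\Phi$.

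This paper settles both problems for time-symmetric and maximal initial data. We write $|F|^2 = \sum_{i<j} F_{ij}^2$ for a two-form $F$. Given positive numbers $\sigma,b_1,\hdots,b_{n-2}$, we put
\[T^{n-2} = \prod_{i=1}^{n-2} \mathbb{R}/b_i\mathbb{Z}, \qquad T = (\mathbb{R}/\sigma\mathbb{Z}) \times T^{n-2}, \qquad \gamma = d\xi^2 + \sum_{i=1}^{n-2} dx_i^2.\]
Here $\xi$ is the coordinate on the first factor of $T$, and $x=(x_1,\hdots,x_{n-2})$ is the projection to $T^{n-2}$.

\begin{definition}
\label{models}
Let $n \geq 3$, $\lambda \in \{0,1\}$, and $c \geq 0$, with $\lambda+c>0$. Put
\begin{gather*}
f(\rho) = \lambda \rho^2 - (\lambda-c) \rho^{2-n} - c \rho^{4-2n}, \\
q = \sqrt{\frac{(n-1)(n-2)c}{2}}, \qquad \beta = \frac{4\pi}{n\lambda+(n-2)c}.
\end{gather*}
For $\rho>1$, $\tau \in \mathbb{R}/\beta\mathbb{Z}$, and $z \in \mathbb{R}^{n-2}$, define
\[g_{\lambda,c} = \frac{d\rho^2}{f(\rho)} + f(\rho) \, d\tau^2 + \rho^2 \sum_{i=1}^{n-2} dz_i^2, \qquad A_{\lambda,c} = \frac{q}{n-2} \, (1-\rho^{2-n}) \, d\tau.\]
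Both tensors extend smoothly across $\rho=1$ to $\mathbb{R}^2 \times \mathbb{R}^{n-2}$. For $\lambda=0$ we obtain Melvin's universe, and for $\lambda=1$ the magnetic AdS solitons.
\end{definition}

\begin{theorem}
\label{melvin.theorem}
Let $3 \leq n \leq 7$ and $\Phi>0$. Let $(M,g)$ be a compact, connected, orientable manifold of dimension $n$, let $A$ be a one-form on $M$, and let $F=dA$. Assume the following:
\begin{itemize}
\item The boundary $\partial M$ is isometric to $(T,\gamma)$, and its mean curvature $H$ with respect to the outward normal is positive.
\item The map $x: \partial M \to T^{n-2}$ has a smooth extension to $M$.
\item The pull-back of $A$ to $\partial M$ equals $\frac{\Phi}{\sigma} \, d\xi$.
\item The scalar curvature satisfies $R \geq 2|F|^2$.
\end{itemize}
Then
\begin{equation}
\label{melvin.inequality}
\frac{1}{|\partial M|} \int_{\partial M} H \leq \mathcal{H}(\sigma,\Phi) := \frac{2\pi}{\sigma} \Big( 1 + \frac{2(n-2)}{n-1} \, \frac{\Phi^2}{\sigma^2} \Big)^{-\frac{n-1}{n-2}}.
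\end{equation}
If equality holds, there is a local isometry from a region $\{\rho \leq \rho_0\}$ of some $(\mathbb{R}^2 \times \mathbb{R}^{n-2},g_{0,c})$ onto $M$ which pulls $F$ back to $dA_{0,c}$.
\end{theorem}

The number $\mathcal{H}(\sigma,\Phi)$ is the mean curvature of the cylinder in Melvin's universe which has circumference $\sigma$ and encloses the flux $\Phi$. Thus (\ref{melvin.inequality}) is sharp for all $\sigma$ and $\Phi$, and it states that the Brown-York energy relative to Melvin's universe is nonnegative. For $n=3$ the bound is $2\pi\sigma^3/(\sigma^2+\Phi^2)^2$.

\begin{remark}
Suppose that a connected orientable $(M,g,A)$ satisfies $R \geq 2|F|^2$ and agrees with Melvin's universe outside a compact set. Cut out a large region $\{\rho \leq \rho_0, \, |z_i| \leq b\}$ and identify opposite faces. The result attains equality in (\ref{melvin.inequality}). Hence $M$ is locally isometric to Melvin's universe.
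\end{remark}

For the second theorem, we equip $[r_0,\infty) \times T$ with the hyperbolic metric $\bar{g} = r^{-2} dr^2 + r^2 \gamma$. A tensor is said to be $O_*(r^{-a})$ if its components in the frame $r\partial_r, r^{-1}\partial_\xi, r^{-1}\partial_{x_i}$ are $O(r^{-a})$, and remain so after any number of differentiations by $r\partial_r,\partial_\xi,\partial_{x_i}$. With $t_+ = \max\{t,0\}$, we set
\[\Phi_* = \pi \sqrt{\frac{2}{(n-1)(n-2)}}, \qquad m(\Phi) = \inf_{0 \leq c<1} \frac{(1-\sqrt{c} \, \Phi/\Phi_*)_+^n}{(1-c)^{n-1}}.\]
The function $m$ satisfies $m(0)=1$, is positive for $\Phi<\Phi_*$, and vanishes for $\Phi \geq \Phi_*$.

\begin{theorem}
\label{ads.theorem}
Let $3 \leq n \leq 7$ and $\Phi \geq 0$. Let $(M,g)$ be a complete, connected, orientable manifold of dimension $n$, let $A$ be a one-form on $M$, and let $F=dA$. Assume the following:
\begin{itemize}
\item Outside a bounded open set, $M$ is diffeomorphic to $[r_0,\infty) \times T$, and the map $x$ extends smoothly from this end to $M$.
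\item For some $\delta \in (0,1)$ and some smooth symmetric $(0,2)$-tensor $Q$ on $T$,
\[g = \bar{g} + r^{2-n} Q + O_*(r^{-n-\delta}), \qquad A = \tfrac{\Phi}{\sigma} \, d\xi + O_*(r^{1-n}).\]
\item The scalar curvature satisfies $R \geq -n(n-1) + 2|F|^2$.
\end{itemize}
Then
\begin{equation}
\label{ads.inequality}
e := \frac{1}{|T|} \int_T n \tr_\gamma Q \geq -\Big( \frac{4\pi}{n\sigma} \Big)^n m(\Phi).
\end{equation}
If equality holds, then $\Phi \leq \Phi_*$, and there is a local isometry from $(\mathbb{R}^2 \times \mathbb{R}^{n-2},g_{1,c})$ onto $M$ which pulls $F$ back to $dA_{1,c}$. The parameter $c \in [0,1]$ is determined by
\begin{equation}
\label{flux.relation}
\frac{\Phi}{\Phi_*} = \frac{2(n-1)\sqrt{c}}{n+(n-2)c}.
\end{equation}
\end{theorem}

For $\Phi \leq \Phi_*$, the solitons attain the bound (Lemma \ref{soliton.energy}). For $\Phi>\Phi_*$, the infimum of the energy is zero and is not attained (Proposition \ref{sharpness}). The gauge field in \cite{Anabalon-Ross} is twice ours when $n=3$, so their critical value $2\pi$ corresponds to $\Phi_*=\pi$.

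\begin{remark}
The curvature hypotheses follow from the Hamiltonian constraint for every maximal Einstein-Maxwell initial data set with magnetic field $F$, also in the presence of an electric field or further matter of nonnegative energy density. We do not treat non-maximal data, dimensions $n \geq 8$, or dynamical stability. The hypothesis on the map $x$ is the one made in \cite{BH1}, \cite{BH2}. It holds for $D^2 \times T^{n-2}$.
\end{remark}

Our starting point is the central idea of Brendle and Hung \cite{BH1}, \cite{BH2}. They carry out the dimension descent of Schoen and Yau \cite{Schoen-Yau} in such a way that each weighted slice retains the original dimension as a parameter. On the final surface they apply a sharp monotonicity formula along parallel curves. The argument is organized as follows.

In Section \ref{preliminaries}, we record some identities for the model solutions.

In Section \ref{surfaces}, we extend the monotonicity formula to include the magnetic flux. The field of the model is inversely proportional to the integrating factor in this formula. For this reason the flux enters as an exact term.

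In Section \ref{slicings}, we construct the weighted slicing and deal with a difficulty that does not occur when $\Phi=0$. For large flux, $\mathcal{H}(\sigma,\Phi)$ is increasing in $\sigma$. A systolic lower bound for the length of the final boundary curve is then of no use. We prove a matching upper bound when the $\xi$-circle is short compared with all other scales.

In Section \ref{melvin.section}, we reach this regime by attaching a quasi-spherical exterior, and deduce (\ref{melvin.inequality}). Such extensions are due to Bartnik \cite{Bartnik} and Shi and Tam \cite{Shi-Tam}. Y.~Wang \cite{Wang} combined them with \cite{BH1} to obtain a sharp bound for fill-ins of flat tori without flux.

In Section \ref{ads.section}, we prove (\ref{ads.inequality}).

In Section \ref{equality}, we treat both equality cases together. As in Woolgar's work \cite{Woolgar}, a minimizer is static. Varying the periods $b_i$ gives a further identity, which annihilates the boundary term in a Reilly-type formula of the kind found by Li and Xia \cite{Li-Xia}. This splits the optical metric. A splitting of that metric also underlies the uniqueness theorem of Galloway, Surya, and Woolgar \cite{GSW}.

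\section{Preliminary results on the model solutions}
\label{preliminaries}

In the metric $g_{\lambda,c}$, we regard $\rho$ as a function of the distance $s \geq 0$ from the axis, so that $\rho'^2 = f(\rho)$ and $\rho(0)=1$. Put
\[X = \rho'/\rho, \qquad G = \rho^{n-1}.\]
These functions are smooth on $[0,\infty)$, and $X>0$ for $s>0$. We have $X = \Psi(1/G)$, where
\[\Psi(y) = \Big( \lambda \, (1-y^{\frac{n}{n-1}}) + c \, y \, (y^{\frac{1}{n-1}}-y) \Big)^{\frac{1}{2}}, \qquad 0<y \leq 1.\]
Let $\sigma_s$ be the length of the $\tau$-circle at distance $s$, let $\Phi_s$ be the integral of $A_{\lambda,c}$ over this circle, and let $H_s$ be the mean curvature of the level set of $s$.

\begin{lemma}
\label{model.identities}
The model has scalar curvature $-n(n-1)\lambda + 2|dA_{\lambda,c}|^2$, and $|dA_{\lambda,c}| = q/G$. Moreover,
\begin{gather}
\label{riccati}
(n-1) X' + \tfrac{n(n-1)}{2} \, (X^2-\lambda) = q^2 G^{-2}, \\
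\label{tangency}
H_s = (n-1) X + \frac{X'}{X}, \qquad 2\pi - 2q\Phi_s = \sigma_s \, G \, \frac{X'}{X}.
\end{gather}
If $\lambda=0$, then $H_s = \mathcal{H}(\sigma_s,\Phi_s)$, and every pair of positive numbers is of the form $(\sigma_s,\Phi_s)$ for exactly one pair $(c,s)$.
\end{lemma}

\textbf{Proof.}
The scalar curvature equals $-\rho^{2-n} \frac{d^2}{d\rho^2}(\rho^{n-2} f)$, which gives the first claim. Differentiating $X^2 = f/\rho^2$ gives
\[2X' = n(\lambda-c) \rho^{-n} + 2(n-1)c \, \rho^{2-2n}.\]
Together with $\sigma_s = \beta\rho X$ and $\Phi_s = \frac{q\beta}{n-2} (1-\rho^{2-n})$, this yields (\ref{riccati}) and (\ref{tangency}). For $\lambda=0$, the same formulas give
\[\rho^{n-2} = 1 + \frac{2(n-2)}{n-1} \, \frac{\Phi_s^2}{\sigma_s^2}, \qquad \sigma_s H_s = 2\pi \rho^{1-n}.\]
Hence $H_s = \mathcal{H}(\sigma_s,\Phi_s)$, and $\Phi_s/\sigma_s$ determines $\rho$. For fixed $\rho$, the length $\sigma_s$ is proportional to $c^{-1/2}$. \qed

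\begin{lemma}
\label{soliton.energy}
Let $0 \leq c \leq 1$. A quotient of $(g_{1,c},A_{1,c})$ by translations in $z$ satisfies the hypotheses of Theorem \ref{ads.theorem}, with $\Phi$ given by (\ref{flux.relation}). It attains equality in (\ref{ads.inequality}).
\end{lemma}

\textbf{Proof.}
The total flux is $\frac{q\beta}{n-2}$, which is (\ref{flux.relation}). Define $r$ by $dr/r = ds$ and $r/\rho \to \beta/\sigma$, and put $\xi = \sigma\tau/\beta$ and $x = \sigma z/\beta$. Expanding the metric gives $Q = (1-c)(\beta/\sigma)^n (\frac{1}{n}\gamma - d\xi^2)$, so that $e = -(1-c)(\beta/\sigma)^n$.

The right hand side of (\ref{flux.relation}) increases from $0$ to $1$ for $c \in [0,1]$. If $\Phi<\Phi_*$, differentiation shows that the infimum defining $m(\Phi)$ is attained at the solution $c$ of (\ref{flux.relation}). Its value is $(1-c)(\frac{n\beta}{4\pi})^n$. If $c=1$, both sides of (\ref{ads.inequality}) vanish. \qed

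\section{A monotonicity formula with magnetic flux}
\label{surfaces}

In this section, $\Sigma$ is a compact, connected, oriented surface whose boundary is non-empty and has length $L$. We write $K$ for the Gaussian curvature, $\kappa$ for the geodesic curvature of $\partial\Sigma$, and $\eta$ for the outward unit normal. Let $\psi$ and $B$ be smooth functions on $\Sigma$ such that
\begin{equation}
\label{surface.condition}
2K - 2\Delta\psi - \frac{n-1}{n-2} \, |\nabla\psi|^2 + n(n-1)\lambda \geq 2B^2.
\end{equation}
We put $b = \inf_{\partial\Sigma} (\kappa + \langle \nabla\psi,\eta \rangle)$.

\begin{lemma}[cf. \cite{BH1}, Theorem 1.1]
\label{connected}
If $b>(n-1)\lambda$, then $\partial\Sigma$ is connected.
\end{lemma}

\textbf{Proof.}
The cited theorem states that $b \leq n-1$ whenever $\partial\Sigma$ is disconnected and (\ref{surface.condition}) holds with $\lambda=1$ and $B=0$. This covers the case $\lambda=1$. If $\lambda=0$, we apply it after multiplying the metric by $\varepsilon^2$. This gives $b \leq (n-1)\varepsilon$ for every $\varepsilon>0$. \qed

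\begin{proposition}
\label{monotonicity}
Suppose that $\partial\Sigma$ is connected. For every $c$ as in Definition \ref{models}, there is a number $y \in (0,1)$ such that
\[b \leq (n-1) \Psi(y) + \frac{2y}{L} \Big( \pi - q \int_\Sigma B \Big).\]
\end{proposition}

\textbf{Proof.}
Let $d$ be the distance from $\partial\Sigma$, let $\ell = \max d$, and let $\Omega_t = \{d>t\}$. We use the following facts about parallel curves; see \cite{SST}, Chapter 4, and \cite{BH1}, Section 2. There are a constant $C$ and a nonnegative function $L(t)$ on $(0,\ell)$ such that $L(0+)=L$, the function $L(t)-Ct$ is decreasing, and $|\Omega_t| \leq C(\ell-t)$. For almost every $t$, the domain $\Omega_t$ has piecewise smooth boundary of length $L(t)$, and
\begin{equation}
\label{hartman}
-L'(t) \geq 2\pi\chi(\Sigma) - \int_{\Omega_t} K.
\end{equation}
The connectedness of $\partial\Sigma$ is used in (\ref{hartman}).

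Below, $X$, $X'$, and $G$ are evaluated at $s=\ell-t$. Define
\[I(t) = 2\pi\chi(\Sigma) - (n-1) X L(t) + \int_{\Omega_t} (\Delta\psi-K), \quad J(t) = G I(t) + 2q \int_{\Omega_t} B.\]
Since $X \geq 0$, the function $J$ is the sum of an increasing function and a Lipschitz function. We have $G' = (n-1)XG$ and $\int_{\Omega_t} \Delta\psi \leq \int_{\partial\Omega_t} |\nabla\psi|$. By (\ref{hartman}) and the co-area formula, for almost every $t$,
\begin{align*}
\frac{J'(t)}{G} &= I'(t) - (n-1) X I(t) - \frac{2q}{G} \int_{\partial\Omega_t} B \\
&\geq \int_{\partial\Omega_t} \Big( (n-1) X' + (n-1)^2 X^2 - (n-1) X |\nabla\psi| \\
&\hspace{25mm} + K - \Delta\psi - \frac{2qB}{G} \Big).
\end{align*}
We insert (\ref{surface.condition}) and (\ref{riccati}) and complete the squares. The result is
\[\frac{J'(t)}{G} \geq \int_{\partial\Omega_t} \Big( \frac{n-1}{2(n-2)} \big( |\nabla\psi| - (n-2) X \big)^2 + \Big( B - \frac{q}{G} \Big)^2 \Big) \geq 0.\]
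So $J$ is increasing. As $t \to \ell$, we have $\limsup J(t) \leq 2\pi\chi(\Sigma) \leq 2\pi$. At the other end, the Gauss-Bonnet theorem gives
\[J(0+) \geq G(\ell) \, L \, \big( b - (n-1) X(\ell) \big) + 2q \int_\Sigma B.\]
The claim follows with $y = 1/G(\ell)$. \qed

\begin{corollary}
\label{melvin.2D}
Suppose that $\lambda=0$, $b>0$, and $\int_\Sigma B \geq \Phi>0$. Then $b \leq \mathcal{H}(L,\Phi)$.
\end{corollary}

\textbf{Proof.}
Choose $c$ and $s$ with $(\sigma_s,\Phi_s) = (L,\Phi)$. By Lemma \ref{connected} and Proposition \ref{monotonicity}, $b$ is at most the supremum of
\[y \mapsto (n-1) \Psi(y) + \frac{2\pi-2q\Phi}{L} \, y.\]
This function is concave, because $\Psi$ is a multiple of the geometric mean of the nonnegative concave functions $y$ and $y^{1/(n-1)}-y$. Differentiating $X = \Psi(1/G)$ gives $(n-1)\Psi'(1/G) = -GX'/X$. By (\ref{tangency}), the function has a critical point at $y = 1/G(s)$, and its value there is $H_s = \mathcal{H}(L,\Phi)$. \qed

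\begin{corollary}
\label{ads.2D}
Suppose that $\lambda=1$ and $b>n-1$. For every $c \in [0,1)$,
\[2 \, (b-(n-1)) \leq (1-c)^{1-n} \Big( \frac{4}{nL} \Big( \pi - q \int_\Sigma B \Big)_+ \Big)^n.\]
\end{corollary}

\textbf{Proof.}
We have $\Psi(y) \leq 1 - \frac{1-c}{2} y^{n/(n-1)}$. For $a \geq 0$, the maximum of $ay - \frac{(n-1)(1-c)}{2} y^{n/(n-1)}$ over $y \geq 0$ is $\frac{1}{2} (1-c)^{1-n} (2a/n)^n$. Now apply Lemma \ref{connected} and Proposition \ref{monotonicity}. \qed

\section{Weighted slicings and the length of the boundary curve}
\label{slicings}

In this section, $(M,g)$ is a compact, connected, oriented manifold of dimension $3 \leq n \leq 7$ with $H>0$. We assume that $\partial M$ is diffeomorphic to $T$, and that $x$ has been extended smoothly to $M$. The boundary metric may be arbitrary.

We use the standard theory of area-minimizing hypersurfaces with free boundary in ambient dimension at most $7$; see \cite{Simon}, \cite{Gruter}, \cite{Gruter-Jost}. Every integral relative homology class contains a minimizer. Its support is a smooth, embedded, two-sided hypersurface which meets the boundary orthogonally. If the ambient metrics converge smoothly, then the boundaries of sets minimizing relative perimeter subconverge to the boundary of such a set, smoothly and with multiplicity one.

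The next result is due to Brendle and Hung \cite{BH1}. We recall the construction because Proposition \ref{length} depends on it.

\begin{proposition}
\label{slicing}
There are compact, connected, oriented submanifolds $\Sigma_2 \subset \hdots \subset \Sigma_n=M$, with $\dim \Sigma_k = k$ and $\partial\Sigma_k \subset \partial M$, and a smooth function $\psi$ on $\Sigma_2$, such that $\int_{\partial\Sigma_2} d\xi \neq 0$ and
\begin{align*}
2K - 2\Delta\psi - \frac{n-1}{n-2} \, |\nabla\psi|^2 &\geq R \quad \text{on } \Sigma_2, \\
\kappa + \langle \nabla\psi,\eta \rangle &= H \quad \text{on } \partial\Sigma_2.
\end{align*}
\end{proposition}

\textbf{Proof.}
Put $\psi_n=0$. Suppose that $\Sigma_k$ and a function $\psi_k$ on $\Sigma_k$ have been chosen, and that $d\xi \wedge dx_1 \wedge \hdots \wedge dx_{k-2}$ has non-zero integral over $\partial\Sigma_k$. We minimize the area with weight $e^{\psi_k}$ in the relative homology class dual to $x_{k-2}|_{\Sigma_k}$. Some component $\Sigma_{k-1}$ of the support satisfies $\int_{\partial\Sigma_{k-1}} d\xi \wedge dx_1 \wedge \hdots \wedge dx_{k-3} \neq 0$.

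Let $\nu$ and $\II$ be the unit normal and second fundamental form of $\Sigma_{k-1}$ in $\Sigma_k$. By stability, the first eigenfunction $v>0$ of the Jacobi operator satisfies
\begin{equation}
\label{jacobi}
-\Delta v - \langle \nabla\psi_k,\nabla v \rangle - \big( \Ric_{\Sigma_k}(\nu,\nu) + |\II|^2 - D^2\psi_k(\nu,\nu) \big) v = \mu v
\end{equation}
with $\mu \geq 0$, and $\langle \nabla v,\eta \rangle = \II_{\partial\Sigma_k}(\nu,\nu) \, v$ on the boundary. Put $\psi_{k-1} = \psi_k + \log v$. The boundary condition shows that $H_{\partial\Sigma_k} + \langle \nabla\psi_k,\eta \rangle$ is unchanged when $k$ is replaced by $k-1$.

Let $S_k = R_{\Sigma_k} - 2\Delta\psi_k - |\nabla\psi_k|^2$, computed on $\Sigma_k$. The Gauss equation and the first variation formula turn (\ref{jacobi}) into
\[S_{k-1} = S_k + |\nabla \log v|^2 + |\II|^2 + 2\mu.\]
By the Cauchy-Schwarz inequality,
\[\frac{|\nabla\psi_{k-1}|^2}{n-k+1} \leq \frac{|\nabla\psi_k|^2}{n-k} + |\nabla \log v|^2,\]
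where the first term on the right is omitted if $k=n$. By induction, $S_k - \frac{1}{n-k} |\nabla\psi_k|^2 \geq R$ for $k<n$. We take $\psi=\psi_2$. \qed

\medskip

Let $Z_k$ denote the flat manifold $(\mathbb{R}/\mathbb{Z}) \times \mathbb{R}^{k-2} \times [0,\infty)$.

\begin{proposition}
\label{length}
Let $(M^j,g^j)$ be a sequence of manifolds as above, with slicings $\Sigma_k^j$ constructed as in Proposition \ref{slicing}, and let $p_j \in \partial\Sigma_2^j$. Suppose that $(M^j,g^j,p_j)$ converges to $Z_n$ in the pointed smooth sense, and that the circle factor of $Z_n$ corresponds to a $\xi$-circle. Then the length of the component of $\partial\Sigma_2^j$ through $p_j$ tends to $1$.
\end{proposition}

\textbf{Proof.}
We may pass to subsequences. We show by descending induction on $k$ that $(\Sigma_k^j,p_j)$ converges smoothly to $Z_k$, that the circle factor is homotopic in $M^j$ to a $\xi$-circle, and that $\psi_k^j-\psi_k^j(p_j) \to 0$ in $C^\infty_{\rm loc}$. The case $k=2$ implies the assertion. Assume the statement for some $k \geq 3$.

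\textit{Step 1: A limiting minimizer.} Choose neighborhoods $U_j$ of $p_j$ in $\Sigma_k^j$ which correspond to products of $\mathbb{R}/\mathbb{Z}$ with half-balls exhausting $\mathbb{R}^{k-2} \times [0,\infty)$. The map $x_{k-2}$ has degree zero on the circle factor, so its cohomology class vanishes on $U_j$. In $U_j$, the minimizing current is therefore the relative boundary of an integer-valued function. Each superlevel set of this function minimizes the weighted relative perimeter. Choose a superlevel set $E_j$ whose relative boundary contains $p_j$. These boundaries converge smoothly, with multiplicity one, to the boundary of a set minimizing relative perimeter in $Z_k$. By reflection we obtain a smooth area-minimizing boundary $N$ in $(\mathbb{R}/\mathbb{Z}) \times \mathbb{R}^{k-1}$.

\textit{Step 2: The limit is flat.} Comparison with the boundary of $(\mathbb{R}/\mathbb{Z}) \times B_a$ shows that the area of $N$ in this set is at most $Ca^{k-2}$. Hence the lift $\tilde{N} \subset \mathbb{R}^k$ has area at most $Ca^{k-1}$ in $B_a$ for $a \geq 1$. Moreover, $\tilde{N}$ is stable, since the positive solution of the Jacobi equation provided by \cite{FCS} lifts to $\tilde{N}$.

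By \cite{Schoen-Simon}, a properly embedded, two-sided, stable minimal hypersurface in $\mathbb{R}^k$, $k \leq 7$, with this area growth is a union of parallel hyperplanes. The area bound allows only finitely many of them. Their union is invariant under the deck translation, so each of them is parallel to that translation. The sheet through the base point meets $\partial Z_k$ orthogonally. Thus $(\Sigma_{k-1}^j,p_j)$ converges to $Z_{k-1}$, with the same circle factor.

\textit{Step 3: The weights.} The lower order coefficients in (\ref{jacobi}) and the coefficient in the boundary condition tend to zero locally. Using cutoff functions with large support in $Z_{k-1}$ as test functions, we find that the first eigenvalues $\mu_j \geq 0$ tend to zero. By the Harnack inequality and Schauder estimates, the functions $v_j/v_j(p_j)$ converge smoothly to a positive harmonic function on $Z_{k-1}$ with Neumann boundary condition. After reflecting and lifting to $\mathbb{R}^{k-1}$, Liouville's theorem shows that the limit is $1$. Hence $\psi_{k-1}^j-\psi_{k-1}^j(p_j) \to 0$. \qed

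\section{Proof of the inequality in Theorem \ref{melvin.theorem}}
\label{melvin.section}

Suppose that $(M,g,A)$ satisfies the hypotheses of Theorem \ref{melvin.theorem} and violates (\ref{melvin.inequality}). Near $\partial M$, we extend $\xi$ so that it is constant along normal geodesics.

\begin{lemma}
\label{preparation}
We may assume that $R>2|F|^2$ on $M$, and that $A = \frac{\Phi}{\sigma} d\xi$ in a neighborhood of $\partial M$.
\end{lemma}

\textbf{Proof.}
Solve $-\Delta w=1$ with $w=0$ on $\partial M$, and replace $g$ by $(1+\varepsilon w)^{4/(n-2)} g$. Since $w \geq 0$, the new metric satisfies $R>2|F|^2$. The boundary metric is unchanged, and $H$ changes by $O(\varepsilon)$. We fix $\varepsilon$ so small that $H>0$ and (\ref{melvin.inequality}) still fails.

Next, let $(t,p)$ be normal coordinates near $\partial M$, and let $\Pi(t,p) = (\vartheta(t),p)$. Here $\vartheta=0$ near $t=0$, $\vartheta(t)=t$ for $t \geq \varepsilon'$, and $0 \leq \vartheta' \leq 1+\varepsilon'$. Extend $\Pi$ by the identity. Then $|\Pi^*F| \leq |F|+O(\varepsilon')$. For small $\varepsilon'$, we may replace $A$ by $\Pi^*A$. \qed

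\medskip

Choose $\alpha>0$ and a smooth function $\tilde{H}$ on $\partial M$ with $0<\tilde{H}<H$ and with mean value $(1+2\alpha)\mathcal{H}(\sigma,\Phi)$. Choose $c$ and $s_0$ such that $(\sigma_{s_0},\Phi_{s_0}) = (\sigma,\Phi)$ in Melvin's universe. After taking a quotient, its exterior region is $[s_0,\infty) \times T$ with
\[g_{0,c} = ds^2+\gamma_s, \qquad A_{0,c} = \tfrac{\Phi_s}{\sigma} \, d\xi, \qquad \gamma_{s_0}=\gamma.\]
Each $\gamma_s$ is flat. Let $u$ solve
\begin{equation}
\label{parabolic}
H_s \, \partial_s u = u^2 \Delta_{\gamma_s} u, \qquad u(s_0,\cdot) = H_{s_0}/\tilde{H}.
\end{equation}
The maximum principle keeps $u$ between two positive constants. Standard parabolic theory \cite{Lieberman} then gives a smooth solution for all $s \geq s_0$. We put $g_+ = u^2 ds^2 + \gamma_s$.

\begin{lemma}
\label{extension}
The metric $g_+$ has the following properties:
\begin{itemize}
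\item Its scalar curvature is $2|dA_{0,c}|_{g_+}^2>0$.
\item The level set of $s$ has mean curvature $H_s/u$, and $1/u \to 1+2\alpha$ uniformly as $s \to \infty$.
\item If $S_j \to \infty$ and $p_j \in \{S_j\} \times T$, then $([s_0,S_j] \times T,\sigma_{S_j}^{-2} g_+,p_j)$ converges smoothly to $Z_n$. The circle factor is the $\xi$-circle.
\end{itemize}
\end{lemma}

\textbf{Proof.}
Let $R_0 = 2|dA_{0,c}|^2_{g_{0,c}}$ be the scalar curvature of the model. For any positive function $u$, the scalar curvature of $u^2 ds^2+\gamma_s$ is
\[u^{-2} R_0 + 2u^{-3} \big( H_s \, \partial_s u - u^2 \Delta_{\gamma_s} u \big).\]
Since $dA_{0,c}$ is a multiple of $ds \wedge d\xi$, we have $2|dA_{0,c}|^2_{g_+} = u^{-2}R_0$. This proves the first statement.

By (\ref{parabolic}), $\partial_s(1/u) = -H_s^{-1}\Delta_{\gamma_s} u$. The volume forms of the metrics $\gamma_s$ are constant multiples of each other. Hence the mean value of $1/u$ equals $1+2\alpha$ for all $s$.

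As $s \to \infty$, the quantities $\rho$, $\sigma_s$, and $H_s$ are asymptotic to positive multiples of $s^{2/n}$, $s^{(2-n)/n}$, and $s^{-1}$, with corresponding estimates for their derivatives. Lift $u$ to $[S/2,S] \times \mathbb{R}^{n-1}$. We use $s/S$ as time, and linear space coordinates which are orthonormal for $S^{-2}\gamma_S$. Then (\ref{parabolic}) takes the form $\partial_t u = u^2 a^{ij}(t) \partial_i\partial_j u$, where the ellipticity and the derivatives of $a^{ij}$ are controlled independently of $S$. The Krylov-Safonov and Schauder estimates imply that the derivatives of $u$ of order $k$ are $O(s^{-k})$ with respect to $g_{0,c}$.

The diameter of $\gamma_s$ is $O(s^{2/n}) = o(s)$. So the oscillation of $u(s,\cdot)$ tends to zero, which proves the second statement. The third statement follows from the same derivative bounds, because $\sigma_s \to 0$ and the other periods of $\gamma_s$ tend to infinity. \qed

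\medskip

To join $g$ and $g_+$, we use the following result.

\begin{theorem}[Brendle-Marques-Neves \cite{BMN}, Theorem 5]
\label{gluing}
Let $g$ and $\tilde{g}$ be smooth metrics on a compact manifold $M$ such that $g=\tilde{g}$ and $H_g>H_{\tilde{g}}$ along $\partial M$. For every $\varepsilon>0$ and every neighborhood $U$ of $\partial M$, there is a smooth metric which equals $g$ outside $U$, equals $\tilde{g}$ near $\partial M$, and has scalar curvature at least $\min\{R_g,R_{\tilde{g}}\}-\varepsilon$.
\end{theorem}

Extend $u$ smoothly to values of $s$ slightly below $s_0$. Identify a collar of $\partial M$ with part of $\{s \leq s_0\}$ by $s = s_0 - t/u(s_0,p)$, where $(t,p)$ are normal coordinates. Then $g=g_+$ along $\partial M$, and the two mean curvatures are $H$ and $\tilde{H}$. Both metrics have positive scalar curvature in a collar on which $F=0$. Theorem \ref{gluing} therefore yields a smooth metric on $M \cup ([s_0,\infty) \times T)$ which equals $g_+$ for $s \geq s_0$ and satisfies $R \geq 2|F|^2$ on $M$.

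Fix $\varepsilon \in (0,1)$ with $(1-\varepsilon)^{-4}<1+\alpha$. Choose a smooth function $\tilde{\Phi}_s$ which equals $\Phi$ for $s$ near $s_0$ and satisfies
\[0 \leq \partial_s \tilde{\Phi}_s \leq \partial_s \Phi_s, \qquad \tilde{\Phi}_s \geq (1-\varepsilon)\Phi_s.\]
We extend $A$ by $\frac{\tilde{\Phi}_s}{\sigma} d\xi$. The extension is smooth, and $R \geq 2|F|^2$ holds on the entire manifold.

Now let $S \to \infty$ along a sequence, and apply Proposition \ref{slicing} to $M \cup ([s_0,S] \times T)$. Let $B$ be the function obtained by evaluating $F$ on an oriented orthonormal frame of $\Sigma_2$. Since $|B| \leq |F|$, condition (\ref{surface.condition}) holds with $\lambda=0$. For large $S$, Lemma \ref{extension} gives
\[b \geq (1+\alpha) \, \mathcal{H}(\sigma_S,\Phi_S).\]
In particular, $\partial\Sigma_2$ is connected by Lemma \ref{connected}. Its length $L$ satisfies $L/\sigma_S \to 1$, by Lemma \ref{extension} and Proposition \ref{length}. We orient $\Sigma_2$ so that its boundary winds positively in $\xi$. Then Stokes' theorem gives $\int_{\Sigma_2} B \geq (1-\varepsilon)\Phi_S$. By Corollary \ref{melvin.2D} and the formula for $\mathcal{H}$,
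\[b \leq \mathcal{H}(L,(1-\varepsilon)\Phi_S) \leq (1+o(1)) \, (1-\varepsilon)^{-4} \, \mathcal{H}(\sigma_S,\Phi_S).\]
This contradicts the choice of $\varepsilon$, and (\ref{melvin.inequality}) is proved.

\section{Proof of the inequality in Theorem \ref{ads.theorem}}
\label{ads.section}

Let $(M,g,A)$ be as in Theorem \ref{ads.theorem}. We may assume that $e<0$. The level sets of $r$ have mean curvature
\[n-1-\tfrac{n}{2} \, r^{-n} \tr_\gamma Q + O(r^{-n-\delta}).\]
To make this constant to leading order, choose a function $\zeta$ on $T$ with $2\Delta_\gamma\zeta = e - n \tr_\gamma Q$. For large $\bar{r}$, consider the compact domain bounded by the graph $\log r = \log \bar{r} + \bar{r}^{2-n}\zeta$. The induced metric on the graph is $(1+o(1)) \bar{r}^2 \gamma$, and its mean curvature is
\begin{align*}
H &= n-1-\bar{r}^{-n} \big( \tfrac{n}{2} \tr_\gamma Q + \Delta_\gamma\zeta \big) + o(\bar{r}^{-n}) \\
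&= n-1-\tfrac{e}{2} \, \bar{r}^{-n} + o(\bar{r}^{-n}).
\end{align*}
In particular, $H>n-1$.

Apply Proposition \ref{slicing} to this domain, and define $B$ as in Section \ref{melvin.section}. Then (\ref{surface.condition}) holds with $\lambda=1$. The curve $\partial\Sigma_2$ is connected, and we may assume that it winds positively in $\xi$. Hence
\[L \geq (1+o(1)) \, \sigma\bar{r}, \qquad \int_{\Sigma_2} B = \int_{\partial\Sigma_2} A \geq \Phi - C\bar{r}^{1-n} L.\]
Fix $c \in [0,1)$. Since $q = \pi\sqrt{c}/\Phi_*$ and $n \geq 3$, we obtain
\[\frac{1}{L} \Big( \pi - q \int_{\Sigma_2} B \Big)_+ \leq \frac{\pi \, (1-\sqrt{c} \, \Phi/\Phi_*)_+ + o(1)}{\sigma\bar{r}}.\]
We substitute this into Corollary \ref{ads.2D}, multiply by $\bar{r}^n$, and let $\bar{r} \to \infty$. This gives
\[-e \leq \Big( \frac{4\pi}{n\sigma} \Big)^n \, \frac{(1-\sqrt{c} \, \Phi/\Phi_*)_+^n}{(1-c)^{n-1}}.\]
Taking the infimum over $c$ proves (\ref{ads.inequality}).

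\begin{proposition}
\label{sharpness}
For every $\Phi>0$, there are data as in Theorem \ref{ads.theorem} for which $e$ is positive and arbitrarily small.
\end{proposition}

\textbf{Proof.}
Given $r_1>0$, take a quotient of a Melvin region with boundary $(T,r_1^2\gamma)$ and flux $\Phi$. It satisfies $R>-n(n-1)+2|F|^2$. As in Lemma \ref{preparation}, we arrange that $A = \frac{\Phi}{\sigma} d\xi$ near its boundary. On $[r_1,\infty) \times T$, consider the same one-form and the metric
\[r^{-2} \big( 1-a(r) r^{-n} \big)^{-1} dr^2 + r^2 \gamma.\]
Here $a$ is nondecreasing and constant near infinity, $0<a<r_1^n$, and $a'(r_1)>0$. The scalar curvature is $-n(n-1)+(n-1) r^{1-n} a'$. If $a(r_1)$ is close to $r_1^n$, the mean curvature at $r=r_1$ is smaller than that of the Melvin region. Theorem \ref{gluing} joins the two pieces while preserving the curvature condition. After a change of the radial coordinate, the resulting data have $e = (n-1) a(\infty) < (n-1) r_1^n$. \qed

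\section{The case of equality}
\label{equality}

We refer to the setting of Theorem \ref{melvin.theorem} as the compact case ($\lambda=0$), and to that of Theorem \ref{ads.theorem} as the asymptotic case ($\lambda=1$). In these two cases we put
\[\mathcal{E} = 2 \int_{\partial M} (\mathcal{H}(\sigma,\Phi)-H), \qquad \mathcal{E} = \int_T \Big( n \tr_\gamma Q + \Big( \frac{4\pi}{n\sigma} \Big)^n m(\Phi) \Big),\]
respectively. Let
\[\mathcal{C} = R+n(n-1)\lambda-2|F|^2, \qquad P = -\Delta + n\lambda + \tfrac{2}{n-1} |F|^2.\]
We have shown that $\mathcal{C} \geq 0$ implies $\mathcal{E} \geq 0$. From now on, we assume that $\mathcal{C} \geq 0$ and $\mathcal{E}=0$. In the compact case, the Dirichlet problem for $P$ is uniquely solvable. The next lemma takes the place of this fact in the asymptotic case.

\begin{lemma}
\label{linear}
In the asymptotic case, let $\varphi = O_*(r^{-a})$ be a smooth function, where $a=n-1+\delta$ or $a=n+\delta$. There is a unique solution of $Pw=\varphi$ which tends to zero at infinity. If $a=n-1+\delta$, then $w = O_*(r^{-a})$. If $a=n+\delta$, then $w = r^{-n}w_0 + O_*(r^{-n-\delta})$ for some $w_0 \in C^\infty(T)$.
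\end{lemma}

\textbf{Proof.}
Let $\bar{w} = r^{-a}$ in the first case, and $\bar{w} = r^{-n}-r^{-n-\delta}$ in the second. For large $r$, we have $P\bar{w} \geq C^{-1} r^{-a}$. The potential of $P$ is at least $n$. Exhaustion and the maximum principle therefore give a unique decaying solution, and $|w| \leq C\bar{w}$ near infinity. Interior estimates give the same bound for all covariant derivatives of $w$.

Let $\partial$ be a coordinate vector field on $T$. In the orthonormal frame of $\bar{g}$, the coefficients of $[P,\partial]$ are $O_*(r^{-n})$. So $\partial w$ tends to zero and $P\partial w = O(r^{-a})$. The same barrier gives $|\partial w| \leq C\bar{w}$. Iterating, we obtain $w = O_*(r^{-\min\{a,n\}})$. If $a=n+\delta$, the equation now reads
\[-(r\partial_r)^2 w - (n-1) \, r\partial_r w + nw = O_*(r^{-n-\delta}).\]
The homogeneous solutions are $r$ and $r^{-n}$, and integration in $r$ gives the expansion. \qed

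\medskip

We define a function $V$ with $PV=0$. In the compact case, we require $V=1$ on $\partial M$. In the asymptotic case, we have $P(r-\frac{1}{2} r^{1-n} \tr_\gamma Q) = O_*(r^{1-n-\delta})$. So Lemma \ref{linear} provides a solution with
\begin{equation}
\label{V.expansion}
V = r - \tfrac{1}{2} \, r^{1-n} \tr_\gamma Q + O_*(r^{1-n-\delta}).
\end{equation}
In both cases, $V>0$ by the maximum principle.

A variation $(h,a)$ of $(g,A)$ will be called admissible if it has compact support in the interior of $M$, or if it equals $\pm(h_i,0)$. In the compact case, $h_i = \chi \, dx_i^2$, where $\chi$ is a cutoff function equal to $1$ near $\partial M$, and $x_i$ is taken constant along normal geodesics. In the asymptotic case, $h_i = \chi \, r^2 dx_i^2$, where $\chi=1$ near infinity. The variation $h_i$ changes the period $b_i$, and leaves $\sigma$ and $\Phi$ fixed. We denote linearizations by a prime. With $(F^2)_{ij} = F_{ik} F_j{}^k$, we have
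\[\mathcal{C}'(h,a) = -\Delta \tr h + \dv\dv h - \langle \Ric-2F^2,h \rangle - 4 \langle F,da \rangle.\]

\begin{proposition}
\label{multiplier}
We have $\mathcal{C}=0$. Moreover, $\mathcal{E}'(h,a) = \int_M V \, \mathcal{C}'(h,a)$ for every admissible variation.
\end{proposition}

\textbf{Proof.}
Consider a function $w$ which vanishes on $\partial M$ in the compact case, and has the form $r^{-n}w_0+O_*(r^{-n-\delta})$ in the asymptotic case. The formula for $\mathcal{C}'$ gives $\mathcal{C}'(wg,0) = (n-1)Pw - w\mathcal{C}$. We claim that
\begin{equation}
\label{green}
\mathcal{E}'(wg,0) = (n-1) \int_M V \, Pw.
\end{equation}
In the compact case, both sides equal $-(n-1) \int_{\partial M} \partial_\nu w$, where $\nu$ is the outward normal. In the asymptotic case, we replace $r$ by $r \, (1-\frac{t}{2n} r^{-n} w_0)$. This brings the metric $g+t(h+wg)$ into the form required in Theorem \ref{ads.theorem}, and $w$ contributes $\frac{n+1}{n} w_0 \gamma$ to the derivative of $Q$ at $t=0$. By Green's formula, both sides of (\ref{green}) equal $(n^2-1) \int_T w_0$.

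Let $\omega=1$ in the compact case. In the asymptotic case, let $\omega$ be a positive smooth function equal to $r^{-n-\delta}$ near infinity. For data of the form in Theorem \ref{ads.theorem}, the terms of order $r^{-n}$ in the scalar curvature cancel, whatever $Q$ is. Also $|F|^2 = O_*(r^{2-2n})$. Consequently, along the family $(g+t(h+wg),A+ta)$, the function $\mathcal{C}$ and its $t$-derivatives are $O_*(r^{-n-\delta})$, uniformly for small $t$.

Given $\varepsilon>0$, we choose $w$ as above so that
\[(n-1) Pw = \varepsilon\omega - \mathcal{C}'(h,a) - \mathcal{C}.\]
Along the corresponding family,
\[\mathcal{C}_t = \big( 1-t(1+w) \big) \, \mathcal{C} + t\varepsilon\omega + O(t^2\omega).\]
This is nonnegative for small $t>0$. Therefore $\mathcal{E}_t \geq 0$ for these $t$, while $\mathcal{E}_0=0$. We differentiate at $t=0$, use (\ref{green}), and let $\varepsilon \to 0$. Since $V\omega$ is integrable, we obtain
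\[\mathcal{E}'(h,a) - \int_M V \, \mathcal{C}'(h,a) \geq \int_M V \, \mathcal{C} \geq 0.\]
The same inequality holds for $(-h,-a)$, and both assertions follow. \qed

\medskip

Variations with compact support now give the static equations
\begin{equation}
\label{static}
V \Ric - D^2V + (\Delta V) \, g = 2V F^2, \qquad \dv(VF)=0.
\end{equation}
The variations $h_i$ give additional information. We abbreviate $Q_{ii} = Q(\partial_{x_i},\partial_{x_i})$ and $\II_{ii} = \II_{\partial M}(\partial_{x_i},\partial_{x_i})$.

\begin{lemma}
\label{first.law}
Let $1 \leq i \leq n-2$. In the compact case, $\int_{\partial M} (\II_{ii}-\partial_\nu V)=0$. In the asymptotic case, $\int_T (Q_{ii}+\tr_\gamma Q)=0$.
\end{lemma}

\textbf{Proof.}
Let $h=h_i$. By (\ref{static}), $V \mathcal{C}'(h,0) = \dv U$, where
\[U = V (\dv h - d \tr h) - h(\nabla V,\cdot) + (\tr h) \, dV.\]
If $h$ is tangential to a family of parallel hypersurfaces with normal $\nu$ and second fundamental form $\II$, then
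\begin{equation}
\label{flux.U}
U(\nu) = -V \langle h,\II \rangle - V \partial_\nu \tr h + (\tr h) \, \partial_\nu V.
\end{equation}

In the compact case, $\tr h=1$ on $\partial M$, and the variation of $H$ is $\frac{1}{2} \partial_\nu \tr h$. The variation of the area element contributes a multiple of $\mathcal{E}=0$. Hence $\mathcal{E}'(h,0) = -\int_{\partial M} \partial_\nu \tr h$. The claim follows from (\ref{flux.U}) and Proposition \ref{multiplier}.

In the asymptotic case, $\mathcal{E}'(h,0) = -n \int_T Q_{ii}$, again because $\mathcal{E}=0$. On the level sets of $r$, formula (\ref{flux.U}) holds up to $O(r^{1-n-\delta})$. Up to $O_*(r^{-n-\delta})$, we have
\[\tr h = 1-r^{-n} Q_{ii}, \quad \langle h,\II \rangle = \tr h - \tfrac{n}{2} r^{-n} Q_{ii}, \quad \frac{\partial_\nu V}{V} = 1+\tfrac{n}{2} r^{-n} \tr_\gamma Q.\]
Therefore $\int_M V \mathcal{C}'(h,0) = \frac{n}{2} \int_T (\tr_\gamma Q-Q_{ii})$. Proposition \ref{multiplier} gives the claim. \qed

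\begin{proposition}
\label{splitting}
There are smooth maps $\theta_i: M \to \mathbb{R}/b_i\mathbb{Z}$ such that the forms $d\theta_1,\hdots,d\theta_{n-2}$ are parallel and orthonormal with respect to $V^{-2}g$. The vector fields $Y_i = V^2 \nabla\theta_i$ satisfy $Y_i(V)=0$ and $F(Y_i,\cdot)=0$. In the compact case, $\theta_i=x_i$ on $\partial M$, and $Y_i$ is tangent to $\partial M$. In the asymptotic case, $\theta_i = x_i+O_*(r^{-n-1})$.
\end{proposition}

\textbf{Proof.}
Fix $i$, and let $x_i$ denote the given extension to $M$. Solve
\[Pw = V^{-1} \dv(V^2 \nabla x_i),\]
with $w=0$ on $\partial M$ or at infinity. In the asymptotic case, the right hand side is $O_*(r^{-n-\delta})$, so Lemma \ref{linear} applies. Put $\theta = x_i+w/V$. This map has the stated boundary behavior. Since $PV=0$, we have $\dv(V^2 \nabla\theta)=0$. Define
\[W = V D^2\theta + dV \otimes d\theta + d\theta \otimes dV, \qquad Y = V^2 \nabla\theta.\]
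Then $\tr W=0$ and $\mathscr{L}_Y g = 2VW$. Commuting derivatives gives
\[\dv W - d \tr W = \big( V \Ric - D^2V + (\Delta V) \, g \big)(\nabla\theta,\cdot).\]
In view of (\ref{static}), it follows that
\begin{equation}
\label{reilly}
\dv \big( W(Y,\cdot) \big) = V |W|^2 + 2V^3 |F(\nabla\theta,\cdot)|^2.
\end{equation}
We integrate this identity over $M$.

\textit{The compact case.} On $\partial M$, we have $V=1$ and $Y = \partial_{x_i} + (\partial_\nu\theta) \nu$. Moreover,
\[W(\partial_{x_i},\nu) = \partial_{x_i}(\partial_\nu\theta) - \II_{ii} + \partial_\nu V, \qquad W(\nu,\nu) = -\tr_{\partial M} W = -H \, \partial_\nu\theta.\]
By Lemma \ref{first.law}, the boundary integral equals $-\int_{\partial M} H (\partial_\nu\theta)^2$, which is nonpositive.

\textit{The asymptotic case.} On the level sets of $r$, we have
\[W(Y,\nu) = \tfrac{1}{2} V \, \partial_\nu(V^2 |\nabla\theta|^2) + Y(V) \, \partial_\nu\theta.\]
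The expansions of $g$, $V$, and $\theta$ give $Y(V) = O(r^{2-n})$, $\partial_\nu\theta = O(r^{-n-1})$, and
\[V^2 |\nabla\theta|^2 = 1 - r^{-n} (Q_{ii}+\tr_\gamma Q) + O_*(r^{-n-\delta}).\]
The boundary integrals thus converge to $\frac{n}{2} \int_T (Q_{ii}+\tr_\gamma Q)$, which vanishes by Lemma \ref{first.law}.

In both cases, we conclude that $W=0$ and $F(Y,\cdot)=0$. In the compact case, $\partial_\nu\theta=0$ as well, since $H>0$. Now $Y$ is a Killing field, so it preserves $R$. Because $\mathcal{C}=0$, it also preserves $|F|^2$, and therefore commutes with $P$. The function $Y(V)$ satisfies $P(Y(V))=0$ and vanishes on $\partial M$ or at infinity. Hence $Y(V)=0$.

The Hessian of $\theta$ with respect to $V^{-2}g$ equals $V^{-1}(W-\langle \nabla V,\nabla\theta \rangle \, g)$, which is zero. So the inner products of the forms $d\theta_i$ with respect to $V^{-2}g$ are constant. Their values on $\partial M$, or at infinity, are $\delta_{ij}$. \qed

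\medskip

We can now identify $M$. The fields $Y_i$ are commuting Killing fields with complete flows. They preserve $V$, and they preserve $F$ because $dF=0$ and $F(Y_i,\cdot)=0$. Let $\Sigma$ be a component of a level set of $(\theta_1,\hdots,\theta_{n-2})$. The flows define a local diffeomorphism $\Sigma \times \mathbb{R}^{n-2} \to M$, which is onto since $M$ is connected. Under this map, $g$ and $F$ pull back to
\[g_\Sigma + V^2 \sum_{i=1}^{n-2} dz_i^2 \qquad \text{and} \qquad B \, d\mathrm{vol}_\Sigma,\]
where $V$ and $B$ are functions on $\Sigma$.

The function $V|_\Sigma$ is non-constant and attains its minimum $V_0$ at an interior point $o$. In the asymptotic case, this holds because $V$ is proper and unbounded. In the compact case, $F$ has integral $\pm\Phi \neq 0$ over a level set of $(\theta_1,\hdots,\theta_{n-2})$. So $F \not\equiv 0$, and the strong maximum principle gives $V<1$ in the interior. We put $\rho=V/V_0$ and rescale the coordinates $z_i$ accordingly.

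The second equation in (\ref{static}) says that $\rho^{n-1}B$ is a constant $q$. We orient $\Sigma$ so that $q \geq 0$, and define $c$ as in Definition \ref{models}. The Ricci tensor of $g$ restricts to $K g_\Sigma - (n-2) \rho^{-1} D_\Sigma^2\rho$ on $\Sigma$. Hence the trace-free part of the first equation in (\ref{static}) shows that $D_\Sigma^2\rho$ is a multiple of $g_\Sigma$.

It follows that the rotation of $\nabla\rho$ by a right angle is a non-trivial Killing field on $\Sigma$, which vanishes at $o$. Near $o$, the surface is therefore rotationally symmetric, with
\[g_\Sigma = \frac{d\rho^2}{f(\rho)} + f(\rho) \, d\tau^2, \qquad f(\rho) = |\nabla\rho|^2.\]
This description persists along the gradient flow of $\rho$ as long as $f>0$. The equation $PV=0$ becomes
\[\frac{df}{d\rho} + (n-2) \frac{f}{\rho} = n\lambda\rho + (n-2) c \, \rho^{3-2n}, \qquad f(1)=0.\]
Its solution is the function $f$ of Definition \ref{models}, which is positive for $\rho>1$. Thus the gradient flow meets no further critical point. In the compact case, it reaches $\partial\Sigma$ at the level $\rho=1/V_0$. In the asymptotic case, it continues indefinitely. In either case, the region swept out is open and closed, so it is all of $\Sigma$. Smoothness at $o$ forces $\tau$ to have period $\beta$. We have therefore obtained the local isometries asserted in Theorems \ref{melvin.theorem} and \ref{ads.theorem}.

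It remains to determine $c$ in the asymptotic case. By (\ref{V.expansion}), the function $V^{n-2}(|\nabla V|^2-V^2)$ converges to $n \tr_\gamma Q$ at infinity. By the formula for $f$, it converges to $-(1-c)V_0^n$. Since $\mathcal{E}=0$ implies $e \leq 0$, we have $c \leq 1$. Since $\theta_i = x_i+O_*(r^{-n-1})$, the end of $\Sigma$ is a graph over the coordinates $(r,\xi)$. Stokes' theorem gives $\Phi = \int_\Sigma B = \frac{q\beta}{n-2}$, which is (\ref{flux.relation}). In particular, $\Phi \leq \Phi_*$. Theorems \ref{melvin.theorem} and \ref{ads.theorem} are now proved.

\end{document}
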